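\documentclass[11pt]{amsart}
\usepackage{latexsym,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\BC{\mathbb C}
\def\BP{\mathbb P}
\def\BQ{\mathbb Q}
\def\BZ{\mathbb Z}
\def\pp#1{\mathbb P^{#1}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cExt{{\mathcal E}xt}
\def\ra{\rightarrow}
\def\ch{\operatorname{ch}}

\begin{document}
\title{Multisecant lines in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X\subset\BC\pp N$ be a smooth variety of codimension $c\geq 2$ whose
$k$-secant lines fill the ambient space. Hartshorne's conjecture predicts,
for $k\geq 6$, that those through a general point form a family of degree
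at least $(k!)^{c-1}$. We prove this bound unconditionally up to a factor
$9^{ck}$, and exactly when $\dim X\geq (2k+1)c-1$. We also show that the
degree is never one when $k\geq 5$. We give applications to the fibers of a
general projection and to congruences of lines, where we prove Peskine's
conjectured classification of the congruences of order one with smooth
fundamental scheme.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of the main results}
Let $V$ be a complex vector space and let $X^n\subset\BP V=\pp N$ be a
smooth connected projective variety of degree $d$ and codimension $c\geq 2$.
A line not contained in $X$ is a {\it $k$-secant line} if it meets $X$ in a
scheme of length at least $k$. The $k$-secant lines through a general point
$z$ form a subvariety of the $\pp{N-1}$ of lines through $z$. It is empty or
has pure dimension $N-1-k(c-1)$, by \cite{GP}. If it is not empty we say that
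the $k$-secant lines {\it fill} $\pp N$, and we write $q_k$ for its degree.
When $N-1=k(c-1)$, this is the classical number of apparent $k$-fold points
of $X$.

For a complete intersection of type $(d_1,\dots,d_c)$ with $N-1\geq k(c-1)$,
\begin{equation}\label{ci}
q_k=(k!)^{c-1}\prod_{j=1}^c\binom{d_j}{k}.
\end{equation}
Other varieties can have far fewer multisecant lines. The twisted cubic has
$q_2=1$, the Veronese surface in $\pp 4$ has $q_3=1$, and the Palatini scroll
in $\pp 5$ has $q_4=1$. For larger $k$, however, filling the space forces the
codimension to be small: it implies $n\geq (k-1)(c-1)$, and so $n>2c$ once
$k\geq 6$. Hartshorne's conjecture \cite{Ha} then predicts that \eqref{ci}
holds, and in particular that $q_k\geq (k!)^{c-1}$.

Our main result gives lower bounds of this kind without assuming the
conjecture, and with no restriction on the degree or the canonical class.

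\begin{theorem}[Multisecant gap]\label{main}
Let $X^n\subset\pp N$ be smooth and connected, of codimension $c\geq 2$.
Suppose that the $k$-secant lines of $X$ fill $\pp N$. Then:
\begin{enumerate}
\item $q_k\geq (k!)^{c-1}/9^{ck}$.
\item If $n\geq (2k+1)c-1$, then $(k!)^{c-1}$ divides $q_k$. In particular
$q_k\geq (k!)^{c-1}$.
\item If $k\geq 5$, then $q_k\neq 1$.
\end{enumerate}
\end{theorem}

Complete intersections of type $(k,\dots,k)$ show that (2) is sharp, and that
the least possible value of $\log q_k$ is asymptotic to $(c-1)\log k!$ as
$k\ra\infty$, uniformly in $c$. The three examples above show that (3) is
sharp.

The first application bounds multisecant lines by the degree and codimension
alone.

\begin{corollary}\label{fibers}
Let $X\subset\pp N$ be smooth and connected, of degree $d$ and codimension
$c\geq 2$. Every fiber of the projection of $X$ from a general point has
length less than $25\,d^{1/c}$.
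\end{corollary}

The same complete intersections show that the constant $25$ cannot be
replaced by a number smaller than $1$.

\medskip

The second application is a classification. A {\it congruence} is an
$(N-1)$-dimensional subvariety $\Sigma$ of the Grassmannian of lines in
$\pp N$. It has {\it order one} if exactly one of its lines passes through a
general point. Restricting covectors to this line gives a surjection
\begin{equation}\label{fund}
\Omega_{\pp N}(2)\ra \cI_X(k),
\end{equation}
where $X$ is a subscheme of codimension at least two. Following \cite{Pe},
$X$ is the {\it fundamental scheme} of $\Sigma$ and $k$ is its {\it secant
index}. The next statement is Conjecture 4.11 of \cite{Pe}.

\begin{theorem}[Peskine's conjecture]\label{peskine}
Let $\Sigma$ be an irreducible Cohen--Macaulay congruence of order one whose
fundamental scheme $X$ is smooth. Then $\Sigma$ consists of one of the
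following:
\begin{enumerate}
\item the lines through a point;
\item the lines joining two complementary linear spaces;
\item the trisecant lines of a projected Severi variety in $\pp 4$, $\pp 7$,
$\pp{13}$ or $\pp{25}$;
\item the quadrisecant lines of a Palatini scroll, that is, of a smooth
threefold in $\pp 5$ which is the degeneracy locus of a map
$\cO^{\oplus 4}\ra\Omega_{\pp 5}(2)$;
\item the quadrisecant lines of a Peskine sixfold, that is, of a smooth
sixfold in $\pp 9$ of the form
$\{x\mid \operatorname{rank}\tau(x,\cdot,\cdot)\leq 6\}$ with
$\tau\in\Lambda^3V^*$.
\end{enumerate}
\end{theorem}

All five cases occur, see \cite{Pe}.

\subsection{Related work and problems}

\subsubsection{Fubini's theorem}
Landsberg and Robles \cite{LR} classified the codimension two varieties whose
lines of second order contact automatically have third order contact. Their
main application was a case of the Debarre--de Jong conjecture, which has now
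been proved by Yu \cite{Yu}. They also asked what can be said when osculating
lines are replaced by $k$-secant lines, and that question is the starting
point here. Theorem \ref{main} describes the gap between having no $k$-secant
line through a general point and having one. Theorem \ref{peskine} classifies
an extremal class of varieties containing all their $(k+1)$-secant lines. We
do not classify all varieties with the latter property.

\subsubsection{Congruences of order one}
Peskine \cite{Pe} proved Theorem \ref{peskine} for $k\leq 3$, using Zak's
classification of Severi varieties \cite{Zak}, and we use his result. He
observed that Hartshorne's conjecture would leave only the numerical
possibilities $(k,N)=(4,5),(4,9),(5,6)$ open. The congruences in cases (3)
and (5) are studied in \cite{IM} and \cite{DFMR}. In codimension two there is
overlap with De Poi's work on threefolds in $\pp 5$ with $q_4=1$ \cite{DP},
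and with the classification of rank two Fano bundles over manifolds with
$b_2=b_4=1$ in \cite{MOS}. Theorem \ref{main}(3) makes no assumption on the
fundamental scheme.

\subsubsection{Hartshorne's conjecture}
Ran \cite{Ran} used multisecant lines to study this conjecture in codimension
two, and his count of them is a product of values of a Chern polynomial.
Proposition \ref{product} is the same formula in arbitrary codimension. It is
an instance of the multiple point formulas of Kleiman \cite{Kl}, and we
include a proof for completeness. Combining the Barth--Larsen theorem with
Schwarzenberger's integrality conditions \cite{Sch} is also classical in
codimension two. For recent progress on the conjecture when the degree is
small, see Fedorov \cite{Fe}.

Our results do not imply that $X$ is a complete intersection. We also leave
open whether $q_k\geq (k!)^{c-1}$ holds for $k\geq 5$ in the dimensions not
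covered by Theorem \ref{main}(2).

\subsection{Outline of the proof}
For $k\geq 5$, the Barth--Larsen theorem shows that the Chern classes of the
normal bundle are recorded by a polynomial
$p(t)=\prod_{j=1}^c(\alpha_j-t)\in\BZ[t]$, and residual intersection gives
$$k!\,q_k=p(0)p(1)\cdots p(k-1).$$
For a complete intersection the $\alpha_j$ are the degrees $d_j$. In general
they need not be rational. We show in \S\ref{sec:int} that, for $\delta$ up
to about $(n-c)/2c$, the product $\prod_j\binom{\alpha_j-a}{\delta}$ is still
an integer for every $a\in\BZ$. This gives parts (1) and (2) of Theorem
\ref{main}.

For part (3) we observe that a $k$-fold point of a projection lies many times
on each of the lower multiple point loci. If $q_k=1$, this bounds the values
$p(k-1),p(k-2),\dots$ so tightly that congruences modulo $2$ and $3$
determine them, and they turn out to be impossible (\S\ref{sec:one}).

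Theorem \ref{peskine} is then reduced to $k=4$, and is proved in
\S\ref{sec:peskine}. The blow-up of $\pp N$ along $X$ is a $\pp 1$-bundle
over $\Sigma$. Computing the Chern character of $T\Sigma$ on it gives
$c\leq 3$, and Beilinson's theorem identifies the two remaining cases.

\section{Multiple points}\label{sec:mult}

Throughout, $r=c-1\geq 1$, $H$ is the hyperplane class, and $\cN$ is the
normal bundle of $X$. We use the Barth--Larsen theorem \cite{La} in the form
\begin{equation}\label{BL}
\begin{aligned}
\pi_i(\pp N,X)&=0 &&\text{for } i\leq n-c+1,\\
H^i(X,\BZ)&=H^i(\pp N,\BZ) &&\text{for } i\leq n-c.
\end{aligned}
\end{equation}

\subsection{The multiple point schemes}
Fix a general point $z\in\pp N$. Let $B$ be the blow-up of $\pp N$ at $z$,
viewed as a $\pp 1$-bundle over the $\pp{N-1}$ of lines through $z$. A point
of the $i$-fold fiber product of $B$ over $\pp{N-1}$ is a line $l\ni z$ with
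points $x_1,\dots,x_i\in l$. Let $M_i$ be the closed subscheme of this fiber
product on which the divisor $x_1+\cdots+x_i$ of $l$ is contained in $X$.
Thus $M_1=X$.

The aligned Hilbert scheme theorem of Gruson and Peskine \cite{GP}, in the
case where all the multiplicities are one, gives the following.

\begin{theorem}[Gruson--Peskine]\label{GP}
For general $z$, each $M_i$ is empty or smooth of pure dimension $N-1-ir$.
\end{theorem}

No line through $z$ lies in $X$, so $M_i\ra\pp{N-1}$ is finite. Let $h$ be
the hyperplane class of $\pp{N-1}$ and put $m_i=\int_{M_i}h^{N-1-ir}$. The
$k$-secant lines fill $\pp N$ exactly when $M_k\neq\emptyset$. In that case
$N-1\geq kr$, that is,
\begin{equation}\label{dim}
n\geq (k-1)r.
\end{equation}

\begin{lemma}\label{bounds}
Suppose that $M_k\neq\emptyset$. Then
$$m_k=k!\,q_k,\qquad m_k\leq d^k,\qquad
m_i\geq \frac{k!}{(k-i)!}\quad\text{for } 1\leq i\leq k.$$
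\end{lemma}

\begin{proof}
Let $l$ be a general line in a component of the image of $M_k$. Since
$M_{k+1}$ is empty or has smaller dimension than $M_k$, the scheme $l\cap X$
has length exactly $k$. The fiber of $M_k$ over $l$ is then the scheme of
orderings of the divisor $l\cap X$, which has length $k!$. This gives
$m_k=k!\,q_k$. The fiber is reduced, because $M_k$ is reduced and we are in
characteristic zero. Hence $l\cap X$ consists of $k$ distinct points.

It follows that $M_i$ has $k!/(k-i)!$ distinct points over $l$. The
hyperplanes of $\pp{N-1}$ through the point $l$ cut out a linear system on
$M_i$ with finite base locus. So $\dim M_i$ general members meet in a finite
scheme, which has length $m_i$ and contains these points. This proves the
lower bound for $m_i$.

For the upper bound, take a general linear space $\Lambda\subset\pp{N-1}$ of
codimension $\dim M_k$. Over it lie $m_k$ points of $M_k$, each an ordered
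set of $k$ distinct points of $X$. The ruled join
$J\subset\BP(V^{\oplus k})$ of $k$ copies of $X$ has degree $d^k$. Let $L$ be
the linear space of those $[v_1,\dots,v_k]$ for which all the $v_a$ have the
same image in $V/z$, this image lying in the cone over $\Lambda$. Each of the
$m_k$ ordered sets gives a point of $J\cap L$. This point is isolated, since
any nearby point of $J\cap L$ again gives $k$ distinct points of $X$ on a
line belonging to $\Lambda$. B\'ezout's theorem \cite[Example 8.4.2]{Fu}
gives $m_k\leq d^k$.
\end{proof}

\subsection{The product formula}
We say that $\cN$ has {\it scalar Chern classes} if there are integers
$\gamma_0=1,\gamma_1,\dots,\gamma_c=d$ with $c_j(\cN)=\gamma_jH^j$ in
$H^{2j}(X,\BZ)$. In that case we put
$$p(t)=\sum_{j=0}^c\gamma_j(-t)^{c-j}=\prod_{j=1}^c(\alpha_j-t).$$
The equality $c_c(\cN)=dH^c$ always holds, by the self-intersection formula.
So by \eqref{BL} the Chern classes are scalar whenever $n-c\geq 2r$. By
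\eqref{dim}, this is so whenever $k\geq 5$ and $M_k\neq\emptyset$.

\begin{proposition}\label{product}
If $\cN$ has scalar Chern classes and $N-1\geq kr$, then
$$m_k=p(0)p(1)\cdots p(k-1).$$
\end{proposition}

\begin{proof}
We have $m_1=d=p(0)$. We must show that $m_{i+1}=p(i)m_i$ for $1\leq i<k$,
and may assume that $M_i\neq\emptyset$.

Let $W=M_i\times_{\pp{N-1}}B$, with its natural map $f:W\ra\pp N$. The points
$x_1,\dots,x_i$ give sections of the $\pp 1$-bundle $W\ra M_i$. Let $D$ be
their sum as divisors. Each of these sections is disjoint from the section
contracted to $z$, on which $H$ is trivial. Hence each has class $H$, and
$D\sim iH$.

By definition $D\subset f^{-1}(X)$, and the residual scheme is $M_{i+1}$.
Indeed, let $u$ be an affine coordinate on the lines. Each equation of $X$
restricts to $g(u)\prod_{a\leq i}(u-u_a)$ for some polynomial $g$, and both
the residual scheme and $M_{i+1}$ are defined by these polynomials $g$. By
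Theorem \ref{GP}, $M_{i+1}$ is empty or smooth of codimension $c$ in $W$. The
residual intersection theorem \cite[Theorem 9.2]{Fu} therefore gives, in the
cohomology of $W$,
$$dH^c=f^*[X]=\sum_{j=1}^c(-1)^{j-1}\gamma_{c-j}H^{c-j}D^j+[M_{i+1}].$$
Thus $[M_{i+1}]=p(i)H^c$. Since $H(H-h)=0$ on $B$, we have $H^c=Hh^r$.
Multiplying by $h^{\dim M_i-r}$ and integrating gives $m_{i+1}=p(i)m_i$.
\end{proof}

For a complete intersection $\alpha_j=d_j$, and we recover \eqref{ci}.

\subsection{Integrality, and proof of Theorem \ref{main}(1), (2)}\label{sec:int}

\begin{lemma}\label{integral}
Let $\delta\geq 1$ be an integer with $2\delta c\leq n-c+1$. Then $\cN$ has
scalar Chern classes, and for every $a\in\BZ$ and $0\leq j\leq\delta$,
$$(j!)^c\quad\text{divides}\quad p(a)p(a+1)\cdots p(a+j-1).$$
\end{lemma}

\begin{proof}
We have $n-c\geq 2c-1>2r$, which gives the first assertion. Put
$\nu=\delta c$. By \eqref{BL}, the linear inclusion $\BC\pp\nu\ra\pp N$ is
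homotopic to a continuous map $g:\BC\pp\nu\ra X$. The topological bundle
$g^*\cN$ has Chern classes $\gamma_jH^j$. Since the $K$-group of $\BC\pp\nu$
is generated by $\cO,\cO(1),\dots,\cO(\nu)$, there are integers $n_i$ with
$[g^*\cN]=\sum_{i=0}^\nu n_i[\cO(i)]$. Comparing Chern characters, we get
\begin{equation}\label{sums}
\sum_{b=1}^cF(\alpha_b)=\sum_{i=0}^\nu n_iF(i)
\end{equation}
for every polynomial $F$ of degree at most $\nu$.

Let $\beta(t)=\binom{t-a}{j}$, a polynomial that takes integer values on
$\BZ$. We may apply \eqref{sums} to $F=\beta^s$ for $1\leq s\leq c$. So the
following two power series in $T$ have the same logarithm modulo $T^{c+1}$:
$$\prod_{b=1}^c\bigl(1+\beta(\alpha_b)T\bigr)
\qquad\text{and}\qquad
\prod_{i=0}^\nu\bigl(1+\beta(i)T\bigr)^{n_i}.$$
The second has integer coefficients. The coefficient of $T^c$ in the first is
$$\prod_{b=1}^c\beta(\alpha_b)=\frac{p(a)p(a+1)\cdots p(a+j-1)}{(j!)^c},$$
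which is therefore an integer.
\end{proof}

Now assume that $M_k\neq\emptyset$. If $n\geq (2k+1)c-1$, we can take
$\delta=k$. Then $(k!)^c$ divides $m_k=k!\,q_k$, by Proposition
\ref{product}. This proves part (2).

Part (1) is the inequality
\begin{equation}\label{lower}
m_k\geq \bigl(k!/9^k\bigr)^c.
\end{equation}
It is trivial for $k\leq 5$. For $k\geq 6$ put
$\delta=\lfloor (k-2)/4\rfloor\geq 1$. By \eqref{dim},
$$n-c+1\geq (k-2)r\geq (k-2)c/2\geq 2\delta c,$$
so Lemma \ref{integral} applies. Since $k\leq 4\delta+5\leq 9\delta$, we can
divide $\{0,\dots,k-1\}$ into nine intervals, possibly empty, of lengths
$j_1,\dots,j_9\leq\delta$. The positive integer $m_k$ is then divisible by
$(j_1!\cdots j_9!)^c$. The multinomial coefficient $k!/(j_1!\cdots j_9!)$ is
at most $9^k$, and \eqref{lower} follows.\qed

\begin{proof}[Proof of Corollary \ref{fibers}]
If some fiber has length $k$, then $M_k\neq\emptyset$. By Lemma \ref{bounds},
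\eqref{lower} and the inequality $k!\geq (k/e)^k$, we have
$d^k\geq m_k\geq (k/9e)^{kc}$. So $k\leq 9e\,d^{1/c}<25\,d^{1/c}$.
\end{proof}

\subsection{Order one, and proof of Theorem \ref{main}(3)}\label{sec:one}
Suppose that $k\geq 5$ and $q_k=1$. The Chern classes of $\cN$ are scalar.
Put $a_j=p(k-j)$ for $1\leq j\leq k$. By Proposition \ref{product}, these are
positive integers, and $a_1\cdots a_j=m_k/m_{k-j}$, where $m_0=1$. Lemma
\ref{bounds} gives
\begin{equation}\label{partial}
a_1\cdots a_j\leq j!\quad\text{for } 1\leq j\leq k,
\qquad a_1\cdots a_k=k!.
\end{equation}

We claim that $a_j=j$ for all $j$. If not, let $j$ be the first exception. By
\eqref{partial} we have $1\leq a_j<j$. The polynomial $p(k-s)-s\in\BZ[s]$
vanishes at $s=1,\dots,j-1$, so it is divisible by $(s-1)\cdots(s-j+1)$ in
$\BZ[s]$. Setting $s=j$, we see that $(j-1)!$ divides $j-a_j$, which lies
between $1$ and $j-1$. Only two cases remain:
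\begin{itemize}
\item $j=2$ and $(a_1,a_2)=(1,1)$. Then $p$ takes odd values at two
consecutive integers, and hence at every integer.
\item $j=3$ and $(a_1,a_2,a_3)=(1,2,1)$. Then the values of $p$ at three
consecutive integers, and hence at every integer, are prime to $3$.
\end{itemize}
Both contradict $a_1\cdots a_k=k!$. This proves the claim.

In particular $d=p(0)=k$ and $p(1)=k-1$. Write
$c_j(\cN(-1))=\epsilon_jH^j$, so that
$p(t)=\sum_j\epsilon_j(1-t)^{c-j}$. The bundle $\cN(-1)$ is globally
generated, so every $\epsilon_j$ is nonnegative. If $g$ is the genus of a
general curve section of $X$, adjunction gives $\epsilon_1=2+(2g-2)/d$. This
is positive because $d>1$. As $c\geq 2$, we obtain
$$1=p(0)-p(1)=\epsilon_0+\cdots+\epsilon_{c-1}\geq 1+\epsilon_1>1,$$
a contradiction.\qed

\section{Proof of Peskine's conjecture}\label{sec:peskine}

Let $\Sigma$ and $X$ be as in Theorem \ref{peskine}. Let $S$ be the
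tautological rank two subbundle on $\Sigma$, put $\sigma=c_1(S^*)$, and let
$q:I=\BP(S)\ra\Sigma$ be the universal line. We use the following results
from \cite[Theorems 3.2, 4.6 and 4.9]{Pe}.
\begin{itemize}
\item The map $\pi:I\ra\pp N$ is the blow-up along $X$. If $E$ is its
exceptional divisor, then $\sigma=kH-E$.
\item A line not contained in $X$ belongs to $\Sigma$ if and only if it is a
$k$-secant line.
\item If $k\geq 3$, then $X$ is connected, $N-1=kr$ and $K_\Sigma=-c\sigma$.
\item If $k\leq 3$, then $\Sigma$ is as in case (1), (2) or (3) of Theorem
\ref{peskine}.
\end{itemize}
For $k\geq 3$ we therefore have $q_k=1$, and Theorem \ref{main}(3) excludes
$k\geq 5$. From now on
$$k=4,\qquad N=4r+1,\qquad n=3r.$$
Since $I$ is smooth, $\Sigma$ is a smooth Fano variety. We write
$\Omega=\Omega_{\pp N}$ and $T=T_{\pp N}$.

\subsection{Cohomology of the ideal}

\begin{lemma}\label{cohom}
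The sheaves $\cI_X(3)$ and $\cI_X(1)$ have no cohomology. The map
$\Omega\ra\cI_X(2)$ given by \eqref{fund} is an isomorphism on all cohomology
groups. Finally, $H^i(\cI_X)=H^{i-1}(\Sigma,\operatorname{Sym}^2S)$.
\end{lemma}

\begin{proof}
We have $R\pi_*\cO(-E)=\cI_X$ and $\Omega_{I/\Sigma}=\cO(\sigma-2H)$. Hence
$$H^i(\cI_X(j))=H^i\bigl(I,\Omega_{I/\Sigma}((j-2)H)\bigr).$$
For $j=3$ this line bundle has degree $-1$ on the fibers of $q$, so it has no
cohomology. For $j\leq 2$, relative duality gives
$$H^i(\cI_X(j))=H^{i-1}(\Sigma,\operatorname{Sym}^{2-j}S).$$
This proves the last assertion. For $j=2$ the only nonzero group is
$H^1=\BC$, since $\Sigma$ is Fano. The map $\Omega\ra\cI_X(2)$ comes from the
restriction $\pi^*\Omega\ra\Omega_{I/\Sigma}$. It sends the hyperplane class
to a class of degree one on the fibers of $q$, so it is nonzero on $H^1$.

For $j=1$, note that $S=q_*\cO(H-\sigma)=q_*\cO(E-3H)$ and that
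$R\pi_*\cO(E)=\cO$. So $S$ has the cohomology of $\cO_{\pp N}(-3)$, which
vanishes.
\end{proof}

\subsection{The codimension}

\begin{lemma}\label{codim}
We have $c\leq 3$. If $c=3$, then $K_X=-3H$.
\end{lemma}

\begin{proof}
Assume $c\geq 3$. Put $x=H$ and $y=\sigma-H$. The classes $x+y=\sigma$ and
$xy=c_2(S)$ come from $\Sigma$. Moreover $E=3x-y$ and
$c_1(T_{I/\Sigma})=x-y$.

Since $n-c=2r-1$, \eqref{BL} shows that $\ch_1(\cN)$ is a multiple of $H$,
and that $\ch_2(\cN)$ is a multiple of $H^2$ if $c\geq 4$. In these degrees
write
$$\ch(\cN)=\phi(x)=e^{3x}b(x),\qquad b(x)=c+b_1x+b_2x^2+\cdots.$$
The cokernel of $T_I\ra\pi^*T$ is the bundle $\pi^*\cN/\cO_E(E)$ on $E$
\cite[Lemma 15.4]{Fu}. By the Grothendieck--Riemann--Roch theorem for
$E\subset I$, the class $q^*\ch(T_\Sigma)$ equals
\begin{align*}
\Psi(x,y)&=(N+1)e^x-1-e^{x-y}-(\phi(x)-e^E)(1-e^{-E})\\
&=(4r+2)e^x+b(x)(e^y-e^{3x})+(e^{3x}-e^x)e^{-y}-2.
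\end{align*}
This holds in degrees at most $2$, and also in degree $3$ if $c\geq 4$.

Let $\Psi_i$ be the part of degree $i$. It comes from $\Sigma$, so
$$0=q_*\Psi_i=\frac{\Psi_i(x,y)-\Psi_i(y,x)}{x-y}.$$
The right side is a multiple of $x+y$ for $i=2$, and a linear combination of
$(x+y)^2$ and $xy$ for $i=3$. As $c\geq 3$, the classes $H^2,HE,E^2$ are
linearly independent in $H^4(I,\BQ)$, by the blow-up formula. It follows that
$\Psi_2$, and $\Psi_3$ if $c\geq 4$, are symmetric as polynomials in $x$ and
$y$.

Comparing the coefficients of $x^2$ and $y^2$ gives
$$2r+5-\tfrac92c-3b_1=\tfrac12c,\qquad\text{so}\qquad b_1=-r.$$
Hence $c_1(\cN)=(3c-r)H$. For $c=3$ this is $7H$. Since
$\operatorname{Pic}X=\BZ H$ by \eqref{BL}, we get $K_X=-3H$.

Suppose that $c\geq 4$. The coefficients of $x^3$ and $y^3$ give
$$\tfrac16(4r+28)-\tfrac92c-\tfrac92b_1-3b_2=\tfrac16c,
\qquad\text{so}\qquad b_2=\tfrac16r.$$
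The coefficients of $x^2y$ and $xy^2$ give $b_2-4=\frac12b_1+1$. Thus
$r=15/2$, which is absurd.
\end{proof}

In both remaining cases we study the kernel $\cF$ of \eqref{fund}:
\begin{equation}\label{F}
0\ra\cF\ra\Omega(2)\ra\cI_X(4)\ra 0.
\end{equation}
We use two consequences of Beilinson's spectral sequence \cite{Be} for a
coherent sheaf $\mathcal E$ on $\pp N$. If
$\mathcal E(-1),\dots,\mathcal E(-N)$ have no cohomology, then $\mathcal E$
is a trivial bundle. If the only nonzero cohomology group of
$\mathcal E,\mathcal E(-1),\dots,\mathcal E(-N)$ is
$H^1(\mathcal E(-1))=\BC$, then $\mathcal E\simeq\Omega(1)$.

\subsection{Case $c=2$}
Here $X$ is a threefold in $\pp 5$, and $H^1(\cO_X)=0$ by \eqref{BL}. The
fourfold $\Sigma$ has $K_\Sigma=-2\sigma$, so
$(\operatorname{Sym}^2S)^*\otimes K_\Sigma\simeq\operatorname{Sym}^2S$. Lemma
\ref{cohom} and Serre duality on $\Sigma$ give
$$h^3(\cO_X)=h^3(\operatorname{Sym}^2S)=h^1(\operatorname{Sym}^2S)
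=h^1(\cO_X)=0.$$

Let $P(t)=\chi(\cO_X(t))$. By Lemma \ref{cohom},
$$P(1)=6,\qquad P(2)=22,\qquad P(3)=56.$$
The third difference of $P$ is $d$, so $d=8-P(0)=7-h^2(\cO_X)$. If $g$ is the
sectional genus, the second difference gives $3d+1-g=18$. A general
hyperplane section $Y$ of $X$ therefore satisfies
$$K_Y\cdot H=2g-2-d=5d-36<0,$$
so $H^2(\cO_Y)=0$. By Kodaira vanishing, $H^2(\cO_X)$ injects into
$H^2(\cO_Y)$, and so it vanishes too. Hence $d=7$ and $P(0)=1$, and the third
difference now gives $P(-1)=0$.

Thus $\cI_X$ has no cohomology. Neither does $\cI_X(-1)$, by Kodaira
vanishing and the equality $P(-1)=0$. Together with Lemma \ref{cohom}, this
shows that $\Omega(j-2)\ra\cI_X(j)$ is an isomorphism on cohomology for
$-1\leq j\leq 3$. So $\cF(-1),\dots,\cF(-5)$ have no cohomology, and
$\cF\simeq\cO^{\oplus 4}$. By \eqref{F}, $X$ is a Palatini scroll, and we are
in case (4) of Theorem \ref{peskine}.

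\subsection{Case $c=3$}
Here $X$ is a sixfold in $\pp 9$ with $K_X=-3H$ and $\det\cN=\cO_X(7)$. We
extend \eqref{F} to a resolution, by the method used for Pfaffian subschemes
in \cite{Wa}.

Kodaira vanishing gives $H^i(\cO_X(j))=0$ for $1\leq i\leq 5$ and all $j$.
With Lemma \ref{cohom} we obtain:
\begin{equation}\label{table}
\begin{gathered}
\text{for $0\leq i\leq 6$ and $j\leq 3$, the only nonzero group}\\
\text{$H^i(\cI_X(j))$ is $H^1(\cI_X(2))=H^1(\Omega)=\BC$.}
\end{gathered}
\end{equation}

Since $X$ is smooth of codimension three, $\cF$ has local projective
dimension at most one. Dualizing \eqref{F} gives
\begin{equation}\label{Fdual}
0\ra\cO(-4)\ra T(-2)\ra\cF^*\ra 0
\end{equation}
and $\cExt^1(\cF,\cO)\simeq\det\cN\otimes\cO(-4)=\cO_X(3)$. By
\eqref{Fdual}, $H^i(\cF^*(t))=0$ for $1\leq i\leq 7$ and all $t$, and
$H^0(\cF^*(t))=0$ for $t\leq 0$.

In particular $H^2(\cF^*(-3))=0$, so the generator of
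$\cExt^1(\cF,\cO(-3))\simeq\cO_X$ lifts to a global extension
\begin{equation}\label{G}
0\ra\cO(-3)\ra\cG\ra\cF\ra 0.
\end{equation}
As the extension class generates the $\cExt^1$ sheaf at every point, $\cG$ is
locally free. The dual sequence is
\begin{equation}\label{Gdual}
0\ra\cF^*\ra\cG^*\ra\cI_X(3)\ra 0.
\end{equation}

We now compute $H^i(\cG^*(t))$ for $-9\leq t\leq 0$. For $i\leq 6$, it
follows from \eqref{Gdual} and \eqref{table} that the only nonzero group is
$H^1(\cG^*(-1))=\BC$. For $i\geq 7$, the group is dual to $H^{9-i}(\cG(s))$,
where $s=-10-t\leq -1$. By \eqref{G}, the latter injects into
$H^{9-i}(\cF(s))$. This vanishes by \eqref{F}: the map
$\Omega(2+s)\ra\cI_X(4+s)$ is an isomorphism on $H^0$ and $H^1$ by
\eqref{table}, and $H^2(\Omega(2+s))=0$.

Beilinson's theorem therefore gives $\cG^*\simeq\Omega(1)$. Splicing
\eqref{G} and \eqref{F}, we obtain an exact sequence
$$0\ra\cO(-3)\ra T(-1)\stackrel{\tau}{\longrightarrow}\Omega(2)
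\ra\cI_X(4)\ra 0.$$
By the Euler sequence, a map $T(-1)\ra\Omega(2)$ is a trilinear form
$\tau(x,u,v)$ on $V$ with $\tau(x,x,v)=\tau(x,u,x)=0$. So
$\tau\in\Lambda^3V^*$.

The cokernel of $\tau$ at a point $x$ is the fiber of $\cI_X(4)$ there. It
has dimension one off $X$ and three on $X$. Thus $\tau(x,\cdot,\cdot)$ has
rank $8$ off $X$ and rank $6$ on $X$. The Pfaffians of size $8$ define a
nonzero map $\Omega(2)\ra\cO(4)$ that kills the image of $\tau$. This map
factors through $\cI_X(4)$, so it is a constant multiple of \eqref{fund}, and
these Pfaffians generate $\cI_X$. Hence $X$ is the Peskine sixfold of $\tau$,
and we are in case (5). This completes the proof of Theorem
\ref{peskine}.\qed

\end{document}
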